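# The extremal function of a shell and sharp inequalities for total mean curvature

Claude

*Autonomous unpublished manuscript*

**Abstract.** Using an extremal function for the curvature operator on a shell, we prove that every closed embedded surface in $\mathbb R^3$ satisfies $\int_\Sigma|H|\ge\sqrt{16\pi|\Sigma|}$. In particular, Minkowski's inequality holds for all mean convex domains in $\mathbb R^3$. We also prove Topping's diameter conjecture for surfaces in any codimension, and the sharp inequality between quermassintegrals and volume for all $k$-convex domains in $\mathbb R^n$.

## 1. Introduction

Minkowski proved that the boundary $\Sigma$ of a smooth convex body in $\mathbb R^3$ satisfies
$$\int_\Sigma H\ \ge\ \sqrt{16\pi|\Sigma|},\tag{1.1}$$
where $H=\kappa_1+\kappa_2$. A well-known problem is whether convexity can be weakened to $H\ge0$. This was proved for star-shaped domains by Guan–Li [GL], and for outward minimizing domains by Huisken, using the flow of [HI] (see [FS]). Without a sign condition (1.1) fails, even near the sphere [Gl]. Dalphin–Henrot–Masnou–Takahashi [DHMT] proved it with $|H|$ in place of $H$ for axisymmetric surfaces. For general surfaces, Brendle's Sobolev inequality [Br] gives $\int|H|\ge\sqrt{4\pi|\Sigma|}$.

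There are two related questions. Topping [T1] conjectured that a closed connected surface immersed in $\mathbb R^3$ satisfies
$$\int_\Sigma|H|>2\pi\operatorname{diam}\Sigma,\tag{1.2}$$
where the diameter is extrinsic. He obtained a smaller constant in [T2], and Miura [M] treated axisymmetric surfaces. Trudinger [Tr2] stated the inequality
$$\int_{\partial\Omega}\sigma_k(\kappa)\ \ge\ n\binom{n-1}{k}\,\omega_n^{\frac{k+1}{n}}\,|\Omega|^{\frac{n-k-1}{n}}\tag{1.3}$$
for $k$-convex domains $\Omega\subset\mathbb R^n$, where $\omega_j$ is the volume of the unit ball of $\mathbb R^j$. As noted in [GL], his argument is incomplete. Inequality (1.3) is known for star-shaped $k$-convex domains [GL], for $(k+1)$-convex domains (Chang–Wang [CW], Qiu [Q]), and for $k=1$ (Agostiniani–Fogagnolo–Mazzieri [AFM]). To our knowledge, all three questions have remained open in general. We settle them here.

The method comes from P. Guan's work [G] on intrinsic norms. He solves the homogeneous complex Monge–Ampère equation on a shell, with a constant value on each side, by applying the subsolution method to nondegenerate approximations. He then evaluates the mass of the solution by Bedford–Taylor's boundary integral $\int(\partial u/\partial r)^n\,d^cr\wedge(dd^cr)^{n-1}$. We follow this scheme for the curvature operator of a graph. The normal derivative in the boundary integral is then replaced by
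$$s=\frac{|Dw|}{\sqrt{1+|Dw|^2}}\le1 .$$
So the mass is bounded by a curvature integral over the inner boundary, however far apart the two boundary constants are.

Before stating the results we fix notation. Let $\sigma_k$ be the $k$-th elementary symmetric function and $\Gamma_k=\{\sigma_1,\dots,\sigma_k>0\}$. A domain is $k$-convex if its principal curvatures lie in $\overline\Gamma_k$. Put $g_k=\sigma_k$ on $\Gamma_k$ and $g_k=0$ elsewhere. This function is locally Lipschitz, since $\sigma_k=0$ on $\partial\Gamma_k$. Throughout,
$$1\le k\le n-2,\qquad m=k+1 .$$
For a function $u$ on a domain of $\mathbb R^n$, set
$$W=\sqrt{1+|Du|^2},\qquad X_u=Du/W,\qquad \sigma_m[u]=\sigma_m(DX_u).$$
The eigenvalues $\kappa[u]$ of $DX_u$ are the principal curvatures of the graph. They are also the eigenvalues of $D^2u$ relative to the inner product $W(I+Du\otimes Du)$. We call $u$ *admissible* if $\kappa[u]\in\Gamma_m$.

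Let $K\subset\mathbb R^n$ be compact, $d=\operatorname{dist}(\cdot,K)$ and $K_\varepsilon=\{d\le\varepsilon\}$. Let $S$ be a smooth closed immersed hypersurface with unit normal $\nu$. We say that $S$ *bounds* $K$ if $S\subset K$ and every $x\notin K$ has the form $p+d(x)\nu(p)$ with $p\in S$. The examples we need are the boundary of a smooth domain and the tube around an immersed submanifold. Curvatures are taken so that a sphere with its outer normal has $\kappa>0$. Set
$$Q_k(S)=\int_Sg_k(\kappa).$$
The following proposition provides the approximate extremal functions of the shell $B\setminus K$.

**Proposition 1.1.** *Suppose $S$ bounds $K$. Let $B$ be an open ball containing $K$, and let $\delta>0$. There is $\varepsilon>0$ such that, for every $t>0$, there is an admissible $w_t\in C^\infty(\overline B)$ with*
$$w_t\le0,\qquad w_t|_{\partial B}=0,\qquad w_t\le-t+\varepsilon\ \text{ on }K_\varepsilon,\qquad\int_B\sigma_m[w_t]\le\frac{Q_k(S)}m+\delta .$$

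Our main results are the following. All surfaces and boundaries in the statements are smooth.

**Theorem 1.2.** *Every closed embedded surface $\Sigma\subset\mathbb R^3$ satisfies*
$$\int_\Sigma|H|\ \ge\ \sqrt{16\pi|\Sigma|},$$
*with equality only for round spheres. In particular, (1.1) holds for every bounded mean convex domain.*

For a compact convex set $C\subset\mathbb R^n$ with support function $h_C$, let $V_1(C)=\omega_{n-1}^{-1}\int_{S^{n-1}}h_C$. This functional is strictly increasing under inclusion, and on a segment it equals the length.

**Theorem 1.3.** *Let $\Sigma$ be a closed connected surface immersed in $\mathbb R^n$, $n\ge3$, and let $\vec H$ be the trace of its second fundamental form. Then*
$$\int_\Sigma|\vec H|\ \ge\ 2\pi V_1(\operatorname{conv}\Sigma)\ >\ 2\pi\operatorname{diam}\Sigma .$$

The first inequality is an equality for convex surfaces in $\mathbb R^3$. Long capped cylinders show that the last constant is optimal.

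**Theorem 1.4.** *For every bounded domain $\Omega\subset\mathbb R^n$ and $1\le k\le n-2$,*
$$Q_k(\partial\Omega)\ \ge\ n\binom{n-1}{k}\,\omega_n^{\frac{k+1}{n}}\,|\Omega|^{\frac{n-k-1}{n}} .$$
*In particular, (1.3) holds for every $k$-convex domain.*

Section 2 solves the approximating equation. In Section 3 we prove Proposition 1.1 and compare $w_t$ with convex functions. The three theorems are proved in Section 4.

## 2. Estimates for the extremal function

We use the standard properties of $\Gamma_m$, viewed as a cone of quadratic forms relative to an inner product (see [CNS1]). It is convex, and it is preserved by adding nonnegative forms. On it, $\sigma_m^{1/m}$ is elliptic and concave, and Maclaurin's inequalities hold. The restriction to a hyperplane of a form in $\Gamma_m$ lies in $\Gamma_{m-1}$. In particular:

**(T)** *If $w$ is admissible and $w-v$ has a local maximum at $x$, then $v$ is admissible at $x$ and $\sigma_m[v](x)\ge\sigma_m[w](x)$.*

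Fix a smooth nondecreasing function $\beta$ with $\beta=0$ on $(-\infty,-1]$ and $\beta=1$ on $[0,\infty)$.

**Theorem 2.1.** *Let $B=\{|x|<\rho\}$, $0\le f\in C_c^\infty(B)$, $t>0$ and $0<\eta\le(2\rho)^{-m}$. There is an admissible $w\in C^\infty(\overline B)$, $w\le0$, with*
$$\sigma_m[w]=\eta+f(x)\,\beta(w+t)\ \text{ in }B,\qquad w=0\ \text{ on }\partial B.\tag{2.1}$$

This belongs to the theory of Caffarelli–Nirenberg–Spruck [CNS2] and Lin–Trudinger [LT]. The estimates are short in our situation, so we include them.

*Proof.* Replace $f$ by $\lambda f$, $0\le\lambda\le1$, and write the right side as $\psi(x,w)^m$. Then $\psi\ge\eta^{1/m}$ and $\psi_w\ge0$. For $\lambda=0$ a spherical cap is a solution. Since $\psi_w\ge0$, the set of $\lambda$ with an admissible solution is open. It remains to bound such solutions in $C^2(\overline B)$ independently of $\lambda$. The equation is then uniformly elliptic and concave in $D^2w$, and the Evans–Krylov and Schauder estimates give closedness. Constants in this proof may depend on $\rho,f,t,\eta$.

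*$C^0$ estimates.* Let $\underline w=A(|x|^2-\rho^2)$. For large $A$, we have $\underline w\le-t-1$ on $\operatorname{supp}f$, and $n-1$ of the positive numbers $\kappa[\underline w]$ exceed $1/(2\rho)$. Hence
$$\sigma_m[\underline w]>\eta=\psi(x,\underline w)^m.$$
Let $\overline w\le0$ be a lower spherical cap vanishing on $\partial B$, so flat that $\sigma_m[\overline w]<\eta$. By (T), $\underline w\le w\le\overline w$. In particular,
$$0<c\le w_\nu\le C\quad\text{on }\partial B.\tag{2.2}$$

*$C^1$ estimates.* We work on the graph, with connection $\nabla$, upward normal $N$ and second fundamental form $h$. Put $\vartheta=\langle N,e_{n+1}\rangle=1/W$, $F=\sigma_m^{1/m}$ and $\mathcal L=F^{ij}\nabla_i\nabla_j$. In a principal frame, with $F_i=\partial F/\partial\kappa_i$,
$$\nabla_i\vartheta=-\kappa_i\nabla_iw,\qquad\mathcal Lw=\psi\vartheta,\qquad\mathcal L\vartheta=-\langle\nabla\psi,\nabla w\rangle-\vartheta\sum F_i\kappa_i^2 .$$
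The vector $\nabla w=e_{n+1}-\vartheta N$ has horizontal part of length at most $\vartheta$, and its vertical part is nonnegative. Since $\psi_w\ge0$, we get
$$\mathcal L\vartheta\le C\vartheta-\vartheta\sum F_i\kappa_i^2.\tag{2.3}$$

Suppose $\log\vartheta-aw$, with $a>0$, has an interior minimum. There $\kappa_i=-a\vartheta<0$ whenever $\nabla_iw\ne0$. For such $i$,
$$\sigma_{m-1}(\kappa|i)=\sigma_{m-1}(\kappa)-\kappa_i\sigma_{m-2}(\kappa|i)\ge\sigma_{m-1}(\kappa),$$
where $\kappa|i$ omits $\kappa_i$. So $F_i\ge c(n,m)>0$ by Maclaurin's inequality. Therefore
$$0\le\mathcal L(\log\vartheta-aw)\le C-ca^2|\nabla w|^2=C-ca^2(1-\vartheta^2).$$
For large $a$ this forces $\vartheta\ge1/2$ at the minimum. Together with (2.2), it gives $|Dw|\le C$.

*$C^2$ estimates on the boundary.* We may work at $x_0=\rho e_1$. Choose $\tau>0$ with $\operatorname{supp}f\subset\{|x|<\rho-3\tau\}$, and let $D=B\cap\{x_1>\rho-\tau\}$.

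First, $w_1\ge0$ in $D$. Indeed, for $\rho-\tau\le a<\rho$, both $w$ and $w^a(x)=w(2a-x_1,x')$ solve $\sigma_m=\eta$ in $B\cap\{x_1>a\}$. On the boundary of this set, $w^a\le w$. Near an interior maximum of $w^a-w$, the segment joining the two 2-jets is admissible, so the difference satisfies a linear elliptic equation there. The strong maximum principle then gives $w^a\le w$ throughout. Hence $w_1\ge0$ on $\{x_1=a\}$.

In $D$ the equation is invariant under rigid motions of $\mathbb R^{n+1}$. Its linearization therefore annihilates
$$J=\rho-x_1-ww_1\qquad\text{and}\qquad T_j=x_1w_j-x_jw_1\quad(j\ge2).$$
We have $J\ge\rho-x_1$ in $\overline D$, while $T_j$ is bounded and vanishes on $\partial B$. Thus $|T_j|\le CJ$ on $\partial D$, and hence in $D$. Both sides vanish at $x_0$, so
$$\rho|w_{1j}(x_0)|\le C(1+w_1(x_0)^2)\le C.$$

As in [G], the constant boundary value determines the tangential Hessian: $w_{ij}(x_0)=\rho^{-1}w_1\delta_{ij}$ for $i,j\ge2$. The coefficient of $w_{11}$ in the equation at $x_0$ is therefore
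$$W^{-3}\binom{n-1}{m-1}\Big(\frac{w_1}{\rho W}\Big)^{m-1}.$$
It is bounded below by (2.2). Hence $|w_{11}(x_0)|\le C$.

*Global $C^2$ estimates.* Let $H=\operatorname{tr}h$. Since $m\ge2$, we have $H\ge c$ and $H^2/n\le|h|^2\le H^2$. Simons' identity and the concavity of $F$ give
$$\mathcal LH\ge\Delta\psi+\psi|h|^2-H\sum F_i\kappa_i^2,\qquad\Delta\psi\ge-C(1+H).$$
At an interior maximum of $H/\vartheta$, (2.3) yields
$$0\ge\frac{\mathcal LH}{H}-\frac{\mathcal L\vartheta}{\vartheta}\ge\frac{\psi H}{n}-C .$$
With the boundary estimate, this bounds $H$, and hence $D^2w$. ∎

## 3. The mass of the extremal function

We begin with two lemmas on the divergence structure of $\sigma_m[\cdot]$, which goes back to Reilly [R]. Closely related statements appear in [Tr1] and [DWZ]. For a vector field $X$, write $\sigma^{ij}$ for the derivative of $\sigma_m(DX)$ with respect to the entry $\partial_jX^i$. Since $\sigma_m(DX)$ is a sum of Jacobian minors, $\sum_j\partial_j\sigma^{ij}=0$.

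**Lemma 3.1.** *If $E$ is a smooth bounded domain and $X=s\nu$ on $\partial E$, then*
$$m\int_E\sigma_m(DX)=\int_{\partial E}s^m\sigma_{m-1}(\kappa).$$

*Proof.* We have $m\sigma_m(DX)=\partial_j(\sigma^{ij}X^i)$. At a boundary point with $\nu=e_n$, the flux is $s\,\sigma^{nn}$. Here $\sigma^{nn}$ is $\sigma_{m-1}$ of the tangential block of $DX$, and that block is $s$ times the shape operator. ∎

**Lemma 3.2.** *Let $D$ be a smooth bounded open set, and let $u,w\in C^\infty(\overline D)$ have curvatures in $\overline\Gamma_m$. If $w\le u$ in $D$ and $w=u$ on $\partial D$, then*
$$\int_D\sigma_m[u]\le\int_D\sigma_m[w].$$

*Proof.* Put $u_\tau=(1-\tau)u+\tau w$, $\gamma_\tau=W_\tau(I+Du_\tau\otimes Du_\tau)$ and $X=X_{u_\tau}$. Then $DX=\gamma_\tau^{-1}D^2u_\tau$ and $\partial_\tau X=\gamma_\tau^{-1}D(w-u)$. On $\partial D$ we have $D(w-u)=\mu\nu$ with $\mu\ge0$. Hence
$$\frac d{d\tau}\int_D\sigma_m[u_\tau]=\int_{\partial D}\mu\,\sigma^{ij}(\gamma_\tau^{-1}\nu)^i\nu_j=\int_{\partial D}\mu\,\frac d{dr}\Big|_{r=0}\sigma_m\big(\gamma_\tau^{-1}(D^2u_\tau+r\,\nu\otimes\nu)\big).$$

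Let $T$ be the tangent space of $\partial D$, and compute in a $\gamma_\tau$-orthonormal basis extending one of $T$. The last derivative is a positive multiple of $\sigma_{m-1}$ of the form $D^2u_\tau|_T$, relative to $\gamma_\tau|_T$.

The tangential gradient $q$ of $u_\tau$ does not depend on $\tau$. So $\gamma_\tau|_T$ is a positive multiple of the fixed inner product $I+q\otimes q$. Relative to this inner product, $D^2u|_T$ and $D^2w|_T$ lie in $\overline\Gamma_{m-1}$, and so does their convex combination $D^2u_\tau|_T$. The integrand is therefore nonnegative. ∎

*Proof of Proposition 1.1.* Here $C$ and $C_0$ depend only on $S$. Take $\varepsilon$ so small that $K_{2\varepsilon}\subset B$ and $\Phi(p,r)=p+r\nu(p)$ is a local diffeomorphism on $S\times(-2\varepsilon,2\varepsilon)$. Let
$$\chi(r)=\varepsilon-\sqrt{\varepsilon^2-r^2},\qquad b=\chi(d)\ \text{ on }K_\varepsilon .$$

*Step 1: the barrier.* Let $w\in C^\infty(\overline B)$ be admissible, and let $x$ maximize $w-b$ on $K_\varepsilon$. We claim that $x=\Phi(p,r)$ with $0<r<\varepsilon$, and that
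$$\sigma_m[w](x)\le\varepsilon^{-1}(r/\varepsilon)^k\,g_k(\kappa(p))+C_0.\tag{3.1}$$

Since $\chi'(\varepsilon-)=+\infty$, we have $d(x)<\varepsilon$. Suppose $x\in K$. Then $Dw(x)=0$, because $b=O(d^2)$. The definition of "bounds" implies $\partial K\subset S\subset K$, so $K$ contains a piece of smooth hypersurface through $x$. On this piece $w\le w(x)$. Thus $D^2w(x)\le0$ on a hyperplane. This is impossible, since the restriction lies in $\Gamma_k$ and has positive trace.

So $x=\Phi(p,r)$ with $r=d(x)\in(0,\varepsilon)$. Let $\tilde d$ be the second component of the local inverse of $\Phi$ near $(p,r)$. It is smooth, and $d\le\tilde d$ near $x$, with equality at $x$. Hence $w-\chi(\tilde d)$ has a local maximum at $x$.

Since $X_{\chi(\tilde d)}=(\tilde d/\varepsilon)D\tilde d$, the curvatures of $\chi(\tilde d)$ at $x$ are
$$\big(\varepsilon^{-1},\,s\kappa^r\big),\qquad s=\frac r\varepsilon,\qquad\kappa_i^r=\frac{\kappa_i(p)}{1+r\kappa_i(p)} .$$
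By (T) this vector lies in $\Gamma_m$, so $\kappa^r\in\Gamma_k$. Moreover,
$$\sigma_m[w](x)\le\varepsilon^{-1}s^k g_k(\kappa^r)+s^m\sigma_m(\kappa^r).$$
As $g_k(\kappa^r)\le g_k(\kappa(p))+C\varepsilon$, (3.1) follows.

*Step 2: the choice of $f$.* The right side of (3.1) has integral $Q_k(S)/m+C_0\varepsilon|S|$ over $S\times[0,\varepsilon]$. Choose $0\le G\in C_c^\infty(S\times(-2\varepsilon,2\varepsilon))$ strictly larger than this right side on $S\times[0,\varepsilon]$, with $\int G\le Q_k(S)/m+C\varepsilon$. Define
$$f(x)=\sum_{\Phi(p,r)=x}G(p,r).$$
Then $f\in C_c^\infty(B)$. The Jacobian of $\Phi$ is $1+O(\varepsilon)$, so $\int f\le Q_k(S)/m+C\varepsilon$. Fix $\varepsilon$ and $\eta$ with $C\varepsilon+\eta|B|\le\delta$, with $\eta$ small enough for Theorem 2.1. These choices do not depend on $t$.

Let $w_t$ solve (2.1). Since $\beta\le1$, it satisfies the required mass bound. At a maximum point $x$ of $w_t-b$, Step 1 gives
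$$f(x)\,\beta(w_t(x)+t)<\sigma_m[w_t](x)<G(p,r)\le f(x).$$
Hence $w_t(x)<-t$. As $0\le b\le\varepsilon$, it follows that $w_t\le-t+\varepsilon$ on $K_\varepsilon$. ∎

Keep $B$, $\delta$ and the family $w_t$ fixed. Let $U$ be the open set of points of $B$ that have a neighborhood on which $w_t\to-\infty$ uniformly as $t\to\infty$. Then $K\subset U$. The next lemma follows Bedford–Taylor's comparison argument for capacities [BT].

**Lemma 3.3.** *For every compact $E\subset U$ and every convex $u\in C^\infty(\overline B)$,*
$$m\int_E\sigma_m[u]\le Q_k(S)+m\delta .$$

*Proof.* We may assume $u<0$ on $\overline B$. Take $t$ so large that $w_t<u-1$ on $E$. Let $c\in(-1,0)$ be a regular value of $w_t-u$. Then $D=\{w_t<u+c\}$ is smooth, contains $E$, and is relatively compact in $B$. Lemma 3.2 gives
$$\int_E\sigma_m[u]\le\int_D\sigma_m[u]\le\int_D\sigma_m[w_t]\le\frac{Q_k(S)}m+\delta.\qquad∎$$

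**Lemma 3.4.** *If $k=n-2$, every component $U_0$ of $U$ is convex.*

*Proof.* Let $[y,z]\subset U_0$ be a segment, and let $r$ be the smaller of the distances of $y$ and $z$ to $\partial U_0$. We claim that the open $r/3$-neighborhood of $[y,z]$ lies in $U_0$.

Choose coordinates $(x_1,x')$ with $y=(-L,0)$ and $z=(L,0)$. Put
$$\phi=\frac{|x'|}{1+x_1^2/L^2}.$$
Take $0<\tau<r/3$ with $\{|x_1|\le L,\ \phi\le\tau\}\subset U_0$, and let
$$Y=\{|x_1|\le L,\ \tau\le\phi\le r/3\}.$$
Since $B$ is convex, $Y\subset B$.

The level sets of $\phi$ in $Y$ are hypersurfaces of revolution with one negative and $n-2$ positive principal curvatures. As $\Lambda\to\infty$, $X_{\Lambda\phi}\to D\phi/|D\phi|$ in $C^1(Y)$. So $\sigma_{n-1}[\Lambda\phi]$ converges uniformly to the product of these curvatures, which is negative. By (T), for large $\Lambda$ the function $w_t-\Lambda\phi$ has no interior maximum in $Y$.

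The inner side and the two ends of $Y$ form a compact subset of $U_0$. On this set $w_t\le-M_t$, where $M_t\to\infty$. On the outer side, $w_t\le0$. With $\Lambda_t=3M_t/r$ we thus have
$$w_t\le\Lambda_t(\phi-r/3)$$
on $\partial Y$, and hence on $Y$ for large $t$. So $\{|x_1|<L,\ \phi<r/3\}\subset U_0$, which proves the claim.

By the claim, the set of pairs $(y,z)$ with $[y,z]\subset U_0$ is closed in $U_0\times U_0$. It is also open and nonempty, so it is all of $U_0\times U_0$. ∎

**Proposition 3.5.** *If $S$ bounds a connected compact set $K\subset\mathbb R^n$, then*
$$Q_{n-2}(S)\ge(n-1)\,\omega_{n-1}V_1(\operatorname{conv}K).$$

*Proof.* By Lemma 3.4, $C=\operatorname{conv}K$ is a compact subset of $U$. Let $v$ be a mollification of $\operatorname{dist}(\cdot,C)$. For small $c>0$ and a much smaller mollification radius, $E=\{v\le c\}$ is a smooth convex body with $C\subset E\subset U$. Apply Lemmas 3.1 and 3.3 to $u=\Lambda v$, and let $\Lambda\to\infty$. This gives
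$$Q_{n-2}(S)+m\delta\ge\int_{\partial E}\sigma_{n-2}(\kappa)=(n-1)\int_{S^{n-1}}h_E\ge(n-1)\,\omega_{n-1}V_1(C).$$
The equality is the classical formula for the mean width [S]. Since $\delta$ is arbitrary, the result follows. ∎

## 4. Proofs of the main results

*Proof of Theorem 1.4.* We use a test function of prescribed Gauss curvature, in the spirit of [Tr2]. Take $K=\overline\Omega$ and balls $B'\Supset B\supset K$. Given $0<\theta<1$, choose a positive $\varphi\in C^\infty(\overline{B'})$ with
$$\varphi\ge\theta\,\omega_n/|\Omega|\ \text{ on }K,\qquad\int_{B'}\varphi<\omega_n .$$
The density $(1+|p|^2)^{-(n+2)/2}$ has total mass $\omega_n$ on $\mathbb R^n$. So it has mass $\int_{B'}\varphi$ on some ball.

By Brenier's theorem [B] and Caffarelli's regularity theorem [C], two smooth positive densities of equal mass on closed balls are transported to one another by the gradient of a convex function that is smooth in the interior. We obtain a convex $u\in C^\infty(B')$ with
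$$\sigma_n[u]=W^{-n-2}\det D^2u=\varphi .$$
Maclaurin's inequality gives $\sigma_m[u]\ge\binom nm\varphi^{m/n}$. Lemma 3.3 with $E=K$ yields
$$Q_k(\partial\Omega)+m\delta\ge m\binom nm(\theta\omega_n)^{m/n}|\Omega|^{1-m/n}.$$
Let $\delta\to0$ and $\theta\to1$, and note that $m\binom nm=n\binom{n-1}k$. ∎

*Proof of Theorem 1.3.* For small $r>0$, the map $(p,\xi)\mapsto p+r\xi$ immerses the unit normal bundle of $\Sigma$ as a hypersurface $S_r$ with normal $\xi$. It bounds the connected set $\{\operatorname{dist}(\cdot,\Sigma)\le r\}$.

The principal curvatures of $S_r$ are $1/r$, with multiplicity $n-3$, and $\lambda_i/(1+r\lambda_i)$ for $i=1,2$. Here $\lambda_1,\lambda_2$ are the principal curvatures of $\Sigma$ for the normal $\xi$, so $\lambda_1+\lambda_2=-\langle\vec H,\xi\rangle$. The area element of $S_r$ is $r^{n-3}(1+r\lambda_1)(1+r\lambda_2)\,d\xi\,dA$. Since $g_{n-2}\le(\sigma_{n-2})_+$,
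$$Q_{n-2}(S_r)\le\int_\Sigma\int_{S^{n-3}}\langle-\vec H,\xi\rangle_+\,d\xi\,dA+O(r)=\omega_{n-3}\int_\Sigma|\vec H|+O(r).$$
Now apply Proposition 3.5, let $r\to0$, and use $(n-1)\omega_{n-1}=2\pi\omega_{n-3}$. This proves the first inequality. The second holds because $\operatorname{conv}\Sigma$ strictly contains a segment of length $\operatorname{diam}\Sigma$. ∎

For Theorem 1.2 we need Linhart's inequality [L], and we include its short proof.

**Lemma 4.1.** *The circumradius $R$ of a convex body $C\subset\mathbb R^3$ satisfies $2R\le V_1(C)$.*

*Proof.* Put the circumcenter at $0$. Then $0$ lies in the convex hull of finitely many points $x_i\in C$ with $|x_i|=R$. Hence $h_C(\xi)\ge\max_ix_i\cdot\xi\ge0$.

The part of $S^2$ where $x_i$ realizes this maximum is star-shaped about $x_i/R$, and it lies in the hemisphere centered there. For $0\le\alpha_0\le\pi/2$,
$$\int_0^{\alpha_0}\cos\alpha\sin\alpha\,d\alpha\ge\frac12\int_0^{\alpha_0}\sin\alpha\,d\alpha .$$
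So $x_i\cdot\xi$ has average at least $R/2$ on that part. Thus $\pi V_1(C)=\int_{S^2}h_C\ge2\pi R$. ∎

*Proof of Theorem 1.2.* The square root is strictly subadditive, so we may assume that $\Sigma$ is connected. It then bounds a bounded domain $\Omega$. Let $C=\operatorname{conv}\Sigma$, let $R$ be its circumradius, and put the circumcenter at $0$. Set
$$M=\int_\Sigma|H|,\qquad M_0=2\pi V_1(C).$$
Minkowski's inequality for convex bodies [S] and Lemma 4.1 give
$$16\pi|\partial C|\le M_0^2,\qquad4\pi R\le M_0.\tag{4.1}$$
Equality holds in the first of these only if $C$ is a ball.

We use the minimizing hull [HI, Section 1, Theorem 1.3 and (1.15)]. This is a bounded open set $\Omega'\supset\Omega$ of least perimeter among bounded sets containing $\Omega$. Its boundary $\Sigma'$ is $C^{1,1}$. Writing $Z=\Sigma\cap\Sigma'$, its mean curvature satisfies
$$H'=0\ \text{ on }\Sigma'\setminus Z,\qquad H'=H\ge0\ \text{ a.e. on }Z.$$
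The outer normals of $\Sigma$ and $\Sigma'$ agree on $Z$. By minimality, $|\Sigma'|\le|\partial C|$. Also $\Omega'$ is connected, since a component missing $\Omega$ could be discarded.

Put $M'=\int_{\Sigma'}H'=\int_Z|H|$. Write $\Sigma'$ as a $C^{1,1}$ graph over a nearby smooth surface and mollify the height function. This gives smooth domains whose boundaries converge to $\Sigma'$ in $C^1$ and $W^{2,1}$. Apply Proposition 3.5 to them, with $n=3$ and $g_1=H_+$. In the limit,
$$M_0\le M'\le M.\tag{4.2}$$

The first variation of area under dilation gives $2|\Sigma|=\int_\Sigma H\,x\cdot\nu$, and likewise for $\Sigma'$. When we subtract, the contributions of $Z$ cancel:
$$2\big(|\Sigma|-|\Sigma'|\big)=\int_{\Sigma\setminus Z}H\,x\cdot\nu\le R(M-M')\le R(M-M_0).$$
Combining this with (4.1), we obtain
$$16\pi|\Sigma|\le16\pi|\partial C|+8\pi R(M-M_0)\le M_0^2+2M_0(M-M_0)=M^2-(M-M_0)^2 .$$
This proves the inequality.

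If equality holds, then $M=M_0$ and $16\pi|\partial C|=M_0^2$, so $C$ is a ball. Every point of $\partial C$ is then an extreme point, and so belongs to $\Sigma$. As $\Sigma$ is connected, $\Sigma=\partial C$. ∎

*Remark.* Propositions 1.1 and 3.5 hold in every dimension. The last proof, however, uses dimension three to bound the circumradius by the total mean curvature. Minkowski's inequality for general mean convex domains in $\mathbb R^n$, $n\ge4$, is not settled here. Neither are the inequalities between two curvature integrals for general $k$-convex domains.
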